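\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\e}{\varepsilon}
\newcommand{\U}{\Upsilon}

\begin{document}

\title[Commutativity and minimality of spirals]{The optimal commutativity condition for the non-minimality of sub-Riemannian spirals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Monti and Socionovo proved that spirals do not minimize length in analytic sub-Riemannian manifolds of rank $2$ whose brackets of length at least two commute. We show that it suffices that the brackets of length at least three commute: then, in any rank and step, all minimizers are of class $C^{1,\alpha}$. The same holds for smooth structures under a constant rank condition. Three cannot be replaced by four: in every rank $r\geq3$ we construct a smooth structure whose brackets of length at least four commute and which contains a length-minimizing spiral.
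\end{abstract}

\maketitle

\section{Introduction}

The possible singularities of sub-Riemannian length minimizers are only partly understood. Normal minimizers are smooth, so the question concerns the abnormal ones, whose existence was established in \cite{Mon,LS}. Minimizers have no corners \cite{LM,HL}, and at each point one of their tangents is a line or a half-line \cite{MPV}. They are of class $C^1$ in rank $2$ and step at most $4$ \cite{BCJPS}, and in analytic manifolds of dimension $3$ \cite{BFPR}. Le Donne and Lokutsievskiy \cite{LL} proved $C^{1,1/8}$ regularity when the degree of abnormality is at most $4$, hence in step at most $5$.

On the other hand, nonsmooth minimizers were found in \cite{CJ,RSS,CLN}. The paper \cite{LL} reports an example of Wang and Zelenko with discontinuous velocity, and it announces a nondifferentiable example of very large rank.

After corners, the simplest singularities are spirals. Monti and Socionovo \cite{MS} excluded them for analytic distributions of rank $2$ whose brackets of length at least two commute. For analytic equiregular structures of this kind, Le Donne, Paddeu and Socionovo \cite{LPS} then showed that all minimizers are $C^1$. Here we study how much commutativity is needed.

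Let $M$ be a smooth manifold, $\D\subset TM$ a smooth bracket generating distribution of rank $r\geq2$, and $g$ a smooth metric on $\D$. Given a local frame $X_1,\dots,X_r$ of $\D$, not necessarily orthonormal, and $I=(i_1,\dots,i_k)$, we let $|I|=k$ and $X_I=[X_{i_1},[\dots,[X_{i_{k-1}},X_{i_k}]\dots]]$. We say that $\D$ satisfies condition $(C_q)$ if near each point it has a frame such that
\[
[X_I,X_J]=0\qquad\text{whenever }|I|,|J|\geq q,
\]
and such that $\mathcal A(p)=\mathrm{span}\{X_I(p):|I|\geq q\}$ has constant dimension. The second requirement is automatic for analytic frames; see Section \ref{normal}. Thus the hypotheses of \cite{MS} imply both $(C_2)$ and $(C_3)$.

As in \cite{MS}, a horizontal curve $\gamma:[0,1]\to M$ is a \emph{spiral} if its first two exponential coordinates of the second type, centered at $\gamma(0)$, are
\[
\kappa(t)=te^{i\varphi(t)},\qquad \varphi\in C^1((0,1]),\qquad |\varphi(t)|,\ |\dot\varphi(t)|\to\infty\ \text{ as }t\to0^+ .
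\]
If $r>2$ we also require the other horizontal coordinates to vanish. Our results are the following.

\begin{theorem}\label{A}
Let $(M,\D,g)$ satisfy $(C_3)$. Then every length minimizer $\gamma:[0,T]\to M$, parametrized by arc length, is of class $C^{1,\alpha}$ on $[0,T]$ for some $\alpha>0$. In particular, no initial arc of a spiral is length-minimizing.
\end{theorem}

\begin{theorem}\label{B}
For every $r\geq3$ there is a smooth sub-Riemannian manifold of rank $r$ that satisfies $(C_4)$ and contains a length-minimizing spiral.
\end{theorem}

Thus, in each rank $r\geq3$, the largest $q$ for which $(C_q)$ excludes minimizing spirals is $3$. Theorem \ref{A} puts no bound on rank, step or degree of abnormality. Already in rank $2$ it extends the main theorem of \cite{MS} and the $C^1$ statement of \cite{LPS}. Its conclusion cannot be improved to $C^2$: the structure on $\R^4$ in \cite{CLN} satisfies $(C_3)$ and has a minimizer that is exactly $C^{1,1/2}$.

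In Section \ref{normal} we reduce $(C_q)$ to a normal form over the free Carnot group of step $q-1$. In Section \ref{cut} we show that under $(C_3)$ a minimizer projects to an almost minimizer of the group of step $2$. We cut the curve and restore the end-point with devices, as in \cite{LM,MS}. The grading of the devices by transported brackets is also used in \cite[Section 2]{LL}. The point here is that commutativity controls the interaction of the devices to all orders. Section \ref{nonmin} ends the proof of Theorem \ref{A}.

Sections \ref{graphs}--\ref{spiral} prove Theorem \ref{B}. The spiral turns by a fixed small angle at each of a very sparse sequence of scales. Each turn follows an arc of the Euler soliton, whose minimality in the Engel group is known from \cite{AS}; see also \cite{BM}. The turns are protected by integral constraints with square integrands, as in \cite{Mon,LS,CJ,CLN}. One further coordinate, the barrier, prevents a competitor from compensating for these constraints at larger scales.

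Two cases are not decided here. The structure in Theorem \ref{B} is not analytic, and we do not know whether an analytic one exists. Nor do we know whether $(C_4)$ allows minimizing spirals in rank $2$. Our construction is planar, and the third vector field serves only to obtain H\"ormander's condition.

\section{Normal form and integrals along closed curves}\label{normal}

The brackets $X_I$ with $|I|\geq q$ span an ideal $\mathfrak a$ of the Lie algebra generated by the frame. If the frame is analytic, the Taylor expansion in $t$ of $(e^{tX_i})_*A$, $A\in\mathfrak a$, shows that the flows of the $X_i$ preserve $\mathcal A$. Then $\dim\mathcal A$ is locally constant by Chow's theorem.

Let $N_q$ be the free Carnot group of rank $r$ and step $q-1$, with left-invariant generators $Y_1,\dots,Y_r$, horizontal coordinates $x_1,\dots,x_r$ and Carnot--Carath\'eodory distance $d$. A \emph{horizontal form} is a form $\omega=\sum_ib_i\,dx_i$ with $b_i\in C^\infty(N_q;\R^m)$. It defines on $N_q\times\R^m\ni(n,\zeta)$ the vector fields
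\begin{equation}\label{nf}
X_i=Y_i+b_i(n)\cdot\partial_\zeta,\qquad i=1,\dots,r.
\end{equation}
Along horizontal curves $d\zeta=\omega$. For $|I|\geq q$ we have $X_I=a_I(n)\cdot\partial_\zeta$ with $a_I\in C^\infty(N_q;\R^m)$.

\begin{lemma}\label{lift}
Let $Z_1,\dots,Z_r$ be a frame as in $(C_q)$ near $p\in M$. There are fields \eqref{nf}, bracket generating near the origin, and a smooth map $\pi$ defined there, with $\pi(0)=p$ and $d\pi(X_i)=Z_i\circ\pi$.
\end{lemma}

\begin{proof}
Choose a frame of $\mathcal A$ in $\mathfrak a$. It commutes, so it equals $\partial_{\zeta_1},\dots,\partial_{\zeta_m}$ in suitable coordinates $(\xi,\zeta)$ centered at $p$. Every element of $\mathfrak a$ is then of the form $a(\xi)\cdot\partial_\zeta$. Since $[\partial_{\zeta_k},Z_i]\in\mathfrak a$, we get
\[
Z_i=\bar Z_i(\xi)+\big(B_i(\xi)\zeta+c_i(\xi)\big)\cdot\partial_\zeta .
\]
To a field of this form associate the field $\bar Z_i+B_i(\xi)P\cdot\partial_P$ on the pairs $(\xi,P)$, $P\in GL_m(\R)$. This is a Lie algebra homomorphism that kills $\mathfrak a$, so it defines a local action of $N_q$. Let $n\mapsto(\xi(n),P(n))$ be the orbit map of $(0,\mathrm{Id})$, and set
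\[
\pi(n,\zeta)=(\xi(n),P(n)\zeta),\qquad b_i(n)=P(n)^{-1}c_i(\xi(n)).
\]
Then $d\pi(X_i)=Z_i\circ\pi$. As $d\pi$ maps $\R^m$ isomorphically onto $\mathcal A$, the vectors $a_I$ span $\R^m$.
\end{proof}

If we pull back the metric, short arcs of minimizers of $M$ lift to minimizers with the same control. So it suffices to prove Theorem \ref{A} for the fields \eqref{nf}. The constants in the next two lemmas are uniform on compact sets.

\begin{lemma}\label{loop}
Let $\sigma$ be a closed horizontal curve in $N_q$, based at $n$, with control $v$ and length at most $\delta\leq1$. Then $|\int_\sigma\omega|\leq C\delta^q$. If $j\geq q$, $|\mu|\leq1$ and $\mu\cdot a_I(n)=0$ for $q\leq|I|<j$, then
\[
\Big|\mu\cdot\int_\sigma\omega\Big|\leq C\delta^{j-1}\sum_{|I|=j-1}\int\Big|\sum_iv_i(t)\,\mu\cdot a_{iI}(n)\Big|\,dt+C\delta^{j+1}\leq C\delta^j .
\]
\end{lemma}

\begin{proof}
By the Chen--Strichartz formula \cite{Str}, the flow of $X_v=\sum v_iX_i$ equals $\exp(W_1+\dots+W_j)+O(\delta^{j+1})$. Here $W_k$ is a universal linear combination of integrals over simplices of the brackets $[X_{v(t_1)},[\dots,X_{v(t_k)}]\dots]$. Since $\sigma$ closes in the free group, $W_k=0$ for $k<q$. The other $W_k$ generate translations in $\zeta$, and at $n$ the covector $\mu$ annihilates those with $k<j$. The estimates follow from the form of $W_j$.
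\end{proof}

\begin{lemma}\label{ladder}
Let $\sigma_0,\sigma_1$ be horizontal curves of bounded speed in $N_q$, defined on the same bounded interval, and let $\delta(t)=d(\sigma_0(t),\sigma_1(t))$. Let $\theta$ be a horizontal form whose integral is $O(L^j)$ on short closed horizontal curves of length $L$ based on $\sigma_0$. Let $\sigma$ be the closed curve formed by $\sigma_0$, $\sigma_1$ and shortest curves joining their ends. If $h$ and $\max\delta$ are small and $\int\delta^j\,dt\leq Ch^j$, then $|\int_\sigma\theta|\leq Ch^{j-1}$.
\end{lemma}

\begin{proof}
Divide the interval into pieces of length between $h/2$ and $h$. At the division times join $\sigma_0$ to $\sigma_1$ by shortest curves. This decomposes $\sigma$ into closed curves, each of length at most $C(h+\delta(t))$ for every $t$ in the corresponding piece. Hence $|\int_\sigma\theta|\leq Ch^{-1}\int(h+\delta)^j\,dt$.
\end{proof}

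\section{Cut, devices and end-point equations}\label{cut}

In this section and the next, $N=N_3$ has step $2$. Let $\gamma=(\nu,\zeta):[0,T]\to N\times\R^m$ be a minimizer for the fields \eqref{nf}, parametrized by arc length, with control $u$. Fix $s\geq3$ such that the brackets of length at most $s$ span the tangent space along $\gamma$. The metric at $\gamma(t)$ gives a Euclidean norm $|\cdot|_t$ on controls, hence a left-invariant distance $d_t$ on $N$.

\begin{proposition}\label{almost}
There is $C>0$ such that, for all sufficiently short intervals $J=[t_0,t_0+h]\subset[0,T]$,
\[
h\leq d_{t_0}\big(\nu(t_0),\nu(t_0+h)\big)+Ch^{1+1/(4s)}.
\]
\end{proposition}

The proof occupies this section. We identify $N$ with its Lie algebra. Let $\Phi_t$ be the flow of $X_u$ from time $t$ to time $T$, and let $V_I(t)=d\Phi_t(X_I(\gamma(t)))$. Then $\dot V_I=\sum_iu_iV_{iI}$. Since $\Phi_t$ commutes with translations in $\zeta$, we have $V_I(t)=(0,a_I(\nu(t)))$ for $|I|\geq3$. Put
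\[
E_j=\mathrm{span}\{V_I(t):|I|\leq j,\ 0\leq t\leq T\},\qquad\Lambda_j=E_{j-1}^\perp .
\]
For a covector $\lambda$ we write $\mu$ for its restriction to $\R^m$. If $\lambda\in\Lambda_j$ and $j\geq3$, then for almost every $t$
\begin{equation}\label{ann}
\begin{aligned}
\mu\cdot a_I(\nu(t))&=0&&\text{for }3\leq|I|<j,\\
\textstyle\sum_iu_i(t)\,\mu\cdot a_{iI}(\nu(t))&=0&&\text{for }|I|=j-1.
\end{aligned}
\end{equation}
Letting $j=3,\dots,s$ and letting $\lambda$ run over a basis of $\Lambda_j$, we write the second group of equations as $B(t)u(t)=0$. The matrix $B(t)$ is Lipschitz in $t$.

\subsection*{The cut}
We use the norm $|\cdot|_{t_0}$. Let $\Pi$ be the orthogonal projection onto the span of the singular directions of $B(t_0)$ with singular value at most $h^{1/2}$. On $J$ we have $|B(t_0)u|\leq Ch$, and therefore $|u-\Pi u|\leq Ch^{1/2}$.

Let $v$ be a $d_{t_0}$-optimal control from $\nu(t_0)$ to $\nu(t_0+h)$. Since $\Pi$ induces an endomorphism of $N$, the controls $\Pi v$ and $\Pi u|_J$ have the same end-point. Starting from the identity, this point differs from the end-point of $u|_J$ by $O(h^{3/2})$ in the first layer and by $O(h^{5/2})$ in the second. So $\Pi v$, followed by a control of length at most $Ch^{5/4}$, joins $\nu(t_0)$ to $\nu(t_0+h)$. The \emph{cut} replaces $u|_J$ by this control.

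The new arc and the reverse of $\nu|_J$ form a closed curve $\sigma$ of length $O(h)$. Its control $v_\sigma$ satisfies
\begin{equation}\label{small}
\int|B(t_0)v_\sigma|\,dt\leq Ch^{5/4}.
\end{equation}

\subsection*{The devices}
Choose a basis $V_a=V_{I_a}(t_a)$ of the tangent space, with weights $w_a=|I_a|\leq s$, such that the $V_a$ with $w_a\leq j$ span $E_j$ for each $j$. Small changes of the times preserve this property. We may thus fix two such bases with all times distinct, and use one whose times avoid $J$.

The \emph{device} with parameter $\e_a\in\R$ is inserted at time $t_a$. It is the iterated commutator, according to $I_a$, of the flows of the $X_i$ for time $\ell_a=|\e_a|^{1/w_a}$, reversed if $\e_a<0$. Its length is $O(\ell_a)$, and it acts as
\[
p\mapsto p+\e_aX_{I_a}(p)+O(\ell_a^{w_a+1}).
\]
In $N$ it is the right translation by $\exp(\e_aY_{I_a})$. In particular it is closed in $N$ if $w_a\geq3$. Between two devices, the projection of the curve undergoes a left translation by an element of size $O(|\e|)$. This moves its points by a distance $d=O(|\e|^{1/2})$.

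Let $F(\e)$ be the displacement of the end-point caused by the cut and the devices. It is continuous, and by Lemma \ref{loop}
\[
F(\e)=\sum_a\e_aV_a+O\big(h^3+|\e|^{1+1/s}\big).
\]
By Brouwer's theorem, $F(\e)=0$ for some $\e$ with $|\e|\leq Ch^3$. The devices of weight $1$ and $2$ then have length $O(h^{3/2})$. For the others we need a better estimate.

\subsection*{Length of the devices of higher weight}
Since the cut and these devices do not move the rest of the projection to $N$, we have the exact decomposition
\begin{equation}\label{dec}
0=F(\e)=F_0+\Big(0,\ e+\sum_{w_b\geq3}e_b\Big).
\end{equation}
Here $F_0$ is the displacement caused by the devices of weight at most $2$ alone. The vectors $e$ and $e_b$ are the integrals of $\omega$ over the translated copies of $\sigma$ and of the $b$-th device.

Fix $a$ with $w_a=j\geq3$, and let $\lambda\in\Lambda_j$ be the corresponding element of the dual basis. Put $\ell=\max_{w_b\geq3}\ell_b$. We apply $\lambda$ to each term of \eqref{dec}.

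First, $F_0=\sum_{w_b\leq2}\e_bV_b+O(|\e|^{3/2})$, so $|\lambda(F_0)|\leq Ch^{9/2}$. Moreover, $F_0$ has no component in $N$, by \eqref{dec}. So the curve in $N$ defining $F_0$ has the same ends as $\nu$, and it stays within distance $Ch^{3/2}$ of $\nu$, if we let $\nu$ pause during the devices. Lemmas \ref{loop} and \ref{ladder}, with \eqref{ann}, give $|\lambda(F_0)|\leq Ch^{3(j-1)/2}$. Using the first bound for $j\leq4$ and the second for $j\geq4$, we obtain
\[
|\lambda(F_0)|\leq Ch^{j+1/2}.
\]

Next, join the translate of $\sigma$ to $\nu(t_0)$ by a curve of length $O(h^{3/2})$, run in both directions. Lemma \ref{loop} and \eqref{small} give $|\mu\cdot e|\leq Ch^{j+1/4}$. In the same way,
\[
|\mu\cdot e_b|\leq C(\ell_b+h^{3/2})^j\qquad\text{for }3\leq w_b<j.
\]
Finally, for $w_b\geq j$ we have $\mu\cdot e_b=\e_b\lambda(V_b)+O(h^3\ell^j+\ell^{j+1})$, where $h^3\ell^j\leq h^{3(j+1)}+\ell^{j+1}$. Altogether,
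\[
\ell_a^j\leq C\Big(h^{j+1/4}+\sum_{3\leq w_b<j}\ell_b^j+\ell^{j+1}\Big).
\]
Induction on the weight gives $\ell\leq C(h^{1+1/(4s)}+\ell^{1+1/s})$. As $\ell\leq Ch^{3/s}$ is small, $\ell\leq Ch^{1+1/(4s)}$.

The modified curve has the same ends as $\gamma$. The arc replacing $\gamma|_J$ has length at most $d_{t_0}(\nu(t_0),\nu(t_0+h))+Ch^{5/4}$. The arcs with unchanged control are displaced by $O(h^3)$ in coordinates, so their length changes by $O(h^3)$. The minimality of $\gamma$ now gives Proposition \ref{almost}.

\section{Non-minimality of spirals}\label{nonmin}

The next lemma is a form of the local Lipschitz continuity of the squared distance in step $2$ \cite{AL}; compare also \cite[Lemma 3.4]{LL}.

\begin{lemma}\label{area}
If $n\in N$ and $Z$ belongs to the second layer, then
\[
d(0,n\exp Z)^2\leq d(0,n)^2+C|Z|.
\]
\end{lemma}

\begin{proof}
It suffices to treat $Z=a[Y_1,Y_2]$. Let $\kappa:[0,1]\to\R^r$ be the projection of a constant speed minimizer from $0$ to $n$. We add to $\kappa_1+i\kappa_2$ a closed curve $c$, with $c(0)=0$ and $\dot c=\sum_{k=1}^{r+2}c_ke^{\pm2\pi ikt}$, where the sign is that of $a$.

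The $r+1$ complex linear equations $\int\kappa_j\dot c=0$ and $\int(\dot\kappa_1-i\dot\kappa_2)\dot c=0$ have a nonzero solution. For a solution, the only coordinate of the end-point that changes is the area in the first coordinate plane, by $\pm\sum|c_k|^2/(4\pi k)$. The integral of the squared speed increases by $\sum|c_k|^2$. It remains to rescale $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Put $\beta=1/(4s)$. Given an interval $J\subset[0,T]$ of small length $h$, choose an interval $J'$ with $J\subset J'\subset[0,T]$ and length $H=h^{2/(2+\beta)}$. We use the norm and the distance associated with the initial point of $J'$, so that $|u|=1+O(H)$ on $J'$.

Replace $u$ on $J$ by its mean $u_J$. From $\nu|_{J'}$ we get a curve of length $H-h+h|u_J|+O(H^2)$. Its end-point differs from that of $\nu|_{J'}$ by an element of the second layer of size $O(h^2)$. Proposition \ref{almost} and Lemma \ref{area} give
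\[
h-h|u_J|\leq CH^{1+\beta}+Ch^2/H\leq Ch^{1+1/(8s+1)}.
\]
Therefore
\[
\frac1h\int_J|u-u_J|^2\,dt=\frac1h\int_J|u|^2\,dt-|u_J|^2\leq Ch^{1/(8s+1)}.
\]
By Campanato's criterion, $u$ is H\"older continuous on $[0,T]$ with exponent $1/(16s+2)$. A minimizer in $M$ is covered by finitely many arcs to which Lemma \ref{lift} applies, so it is $C^{1,\alpha}$.

If an initial arc of a spiral were minimizing, its arc length parametrization would have a nonzero horizontal derivative at the center. Then $e^{i\varphi(t)}$ would converge as $t\to0^+$, which is impossible.
\end{proof}

\section{Two families of stable graphs}\label{graphs}

We begin the proof of Theorem \ref{B}. From now on $N$ is the free Carnot group of rank $2$ and step $3$. Plane curves starting at the origin are lifted to $N$ from the identity. Any positively oriented orthonormal coordinates $(x,y)$ of the plane extend to coordinates $(x,y,z,u,w)$ of $N$, of weights $1,1,2,3,3$, in which horizontal curves satisfy
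\[
dz=y\,dx,\qquad du=z\,dx,\qquad dw=y^2dx .
\]
For a function $G(x,z,u)$ we put $G'=G_x+yG_z+zG_u$, so that $dG=G'dx$ along horizontal curves.

Let $\Omega$ be the space of real horizontal forms with polynomial coefficients of weighted degree at most $D$. It is invariant under rotations and left translations. The polynomials used below have degrees bounded independently of all parameters, and we fix $D$ so large that it exceeds the degrees of their squares.

Let $\Omega_0\subset\Omega$ consist of the forms with zero integral on all closed horizontal curves. Let $\omega=(\omega_1,\dots,\omega_m)$ be a basis of a complement of $\Omega_0$. The corresponding fields \eqref{nf} are bracket generating. Indeed, suppose that $\mu\cdot a_I(n)=0$ for all $|I|\geq4$, and dilate about $n$ a closed curve based at $n$. The integral of $\mu\cdot\omega$ is a polynomial in the dilation factor, and it vanishes to infinite order by Lemma \ref{loop}. So $\mu\cdot\omega\in\Omega_0$ and $\mu=0$.

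We shall often use the following peak estimate, of a kind familiar from \cite{LS,CJ,CLN}.

\begin{lemma}\label{peak}
Let $f$ be $\Lambda$-Lipschitz on a compact interval and vanish somewhere. Let $|\tau|\leq1$, with $\tau\geq1/2$ outside a set of measure $b$. For every even $p\geq2$,
\[
\|f\|_\infty^{p+1}\leq C_p\Lambda\int f^p\,dt,\qquad\int f^p\tau\,dt\geq\frac14\int f^p\,dt-C_p\Lambda^pb^{p+1}.
\]
\end{lemma}

\begin{proof}
We have $|f|\geq\|f\|_\infty/2$ on an interval of length $\|f\|_\infty/(2\Lambda)$, which gives the first inequality. The second follows from $\int f^p\tau\geq\frac12\int f^p-\frac32b\|f\|_\infty^p$ and Young's inequality.
\end{proof}

Let $0<\e\leq1$, and let $\U\in C^{1,1}([-2\e,2\e])$ satisfy $\U(0)=0$ and $|\U'|\leq1/10$. Put
\[
\vartheta=\arctan\U',\qquad\beta=\cos\vartheta(x)\,dx+\sin\vartheta(x)\,dy,\qquad k=(\sin\vartheta)'.
\]
Thus $k$ is the curvature of the graph. We write $\Gamma_a$ for the graph over $[0,a]$. For a point of $N$, we denote by $\Delta y,\Delta z,\Delta u$ the differences between its coordinates and those of the point of the lifted graph with the same $x$.

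\begin{definition}
Let $0<b\leq\e$. A \emph{test curve with parameter $b$} is a unit speed curve $\eta$ in the strip $|x|\leq2\e$, starting at the origin, whose lift has the same end-point as that of some $\Gamma_a$, $0<a\leq\e$, and such that
\[
L(\eta)-\int_\eta\beta\leq b,\qquad\Big|\int_\eta\omega-\int_{\Gamma_a}\omega\Big|\leq\e b^3 .
\]
The graph is \emph{$\e$-stable} if, for all such $b$ and $\eta$,
\begin{equation}\label{stable}
\int_{\Gamma_a}\beta-\int_\eta\beta=\int_\eta k\,\Delta y\,dx\leq\frac b4 .
\end{equation}
\end{definition}

The equality in \eqref{stable} is an integration by parts. Stability persists when $\e$ decreases.

We record some properties of test curves. The functions $\Delta y,\Delta z,\Delta u$ vanish at both ends, and $d\Delta z=\Delta y\,dx$, $d\Delta u=\Delta z\,dx$. The integrals over $\eta$ and $\Gamma_a$ of a form in a bounded subset of $\Omega$ differ by $O(\e b^3)$.

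Since $\int|\dot\eta-e^{i\vartheta}|^2dt\leq2b$, we have $\dot x\geq1/2$ outside a set of measure $Cb$. Hence Lemma \ref{peak} applies with $\tau=\dot x$, and
\begin{equation}\label{time}
t_2-t_1\leq2\big(x(t_2)-x(t_1)\big)+Cb\qquad\text{for }t_1\leq t_2 .
\end{equation}
In particular $L(\eta)\leq C\e$ and $x\geq-Cb$. Writing $\|\cdot\|$ for the norm of $L^2(dt)$, we also have
\begin{equation}\label{osc}
\Big\|\frac d{dt}\Delta y\Big\|^2\leq Cb,\qquad|\Delta y|\leq C\sqrt{b(|x|+b)} .
\end{equation}

\subsection*{Hooks}
The first family changes the initial direction of a parabola. The Euler soliton $(s-2\tanh s,\,2/\cosh s)$ has unit speed, and its curvature equals its second coordinate. For large $s$ it is a graph $y=\mathsf Y(x)$. Direct differentiation shows that the functions $\mathsf Z=-2\tanh s/\cosh s$ and $\mathsf U=\mathsf Y-\mathsf Y^3/6$ satisfy
\begin{equation}\label{sol}
\frac{d\mathsf Z}{dx}=\mathsf Y,\qquad\frac{d\mathsf U}{dx}=\mathsf Z,\qquad\mathsf Z^2=\mathsf Y^2-\frac{\mathsf Y^4}4 .
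\end{equation}
Thus $P_0(\mathsf Z,\mathsf U)=0$ for an irreducible polynomial $P_0$, and $\partial_1P_0$ has only finitely many zeros on this curve.

Given a small $\theta>0$, we translate the variable $x$ so that
\[
0<\mathsf Y,\ -\mathsf Y',\ \mathsf Y''\leq\theta e^{-x}\ \text{ on }[-1,\infty),\qquad\partial_1P_0(\mathsf Z(0),\mathsf U(0))\neq0 .
\]
We extend $\mathsf Y$ by its tangent line for $x\leq-1$. For $\mu\geq0$ and $\ell>0$, the \emph{hook} is the graph of
\[
\U_\ell(x)=\mu x^2+\mathsf Y_\ell(x)-\mathsf Y_\ell(0),\qquad\mathsf Y_\ell(x)=\ell\,\mathsf Y(x/\ell).
\]
Let $\tilde y=y-\mu x^2+\mathsf Y_\ell(0)$. By \eqref{sol}, adding polynomials in $x$ of degree at most $4$ to $z$ and $u$, we get functions $\tilde z,\tilde u$ that equal $\ell^2\mathsf Z(x/\ell)$ and $\ell^3\mathsf U(x/\ell)$ on the lifted hook, for $x\geq-\ell$. Their coefficients stay bounded as $\ell\to0$.

\begin{lemma}\label{hook}
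If $\theta$ is a sufficiently small absolute constant, then for every $\mu\geq0$ there is $\e>0$ such that the hooks with $0<\ell\leq\e$ are $\e$-stable.
\end{lemma}

\begin{proof}
In this proof $C$ is absolute. We choose a small constant $c$, then $\theta$, and then $\e$. Along a test curve $\tilde y=\mathsf Y_\ell+\Delta y$, so the form $\tilde y^2dx$ gives
\[
\Big|\int\big((\Delta y)^2+2\mathsf Y_\ell\,\Delta y\big)dx\Big|\leq C_\mu\e b^3\leq b^3.
\]
By Lemma \ref{peak},
\begin{equation}\label{h1}
\frac14\|\Delta y\|^2+2\int\mathsf Y_\ell\,\Delta y\,dx\leq Cb^3 .
\end{equation}
Let $E=\exp(-\max\{x,0\}/(2\ell))$. From \eqref{time} and \eqref{osc} we get
\begin{equation}\label{h2}
\int E\,dt\leq C(\ell+b),\qquad\int E|\Delta y|\,dt\leq C(\ell+b)^{3/2}b^{1/2}.
\end{equation}
Since $|\mathsf Y_\ell|\leq C(\ell+b)E$, it follows that
\begin{equation}\label{h3}
\|\Delta y\|^2\leq C(\ell+b)^{5/2}b^{1/2}.
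\end{equation}
Let $\vartheta_0$ and $k_0$ be the angle and the curvature of the parabola $y=\mu x^2$.

\emph{Case $b\geq c\ell$.} By \eqref{h3}, $|\int k_0\Delta y\,dx|\leq C_{\mu,c}\,b^{3/2}$. Since $|\sin\vartheta-\sin\vartheta_0|\leq C\theta E$, we also have
\[
\Big|\int(k-k_0)\Delta y\,dx\Big|=\Big|\int(\sin\vartheta-\sin\vartheta_0)\,d\Delta y\Big|\leq C\theta c^{-1/2}b .
\]
This proves \eqref{stable} if $\theta$ and $\e$ are small.

\emph{Case $b\leq c\ell$.} Now $x\geq-\ell$ along $\eta$. By \eqref{h3} and Lemma \ref{peak}, $\|\Delta y\|_\infty\leq Cc^{1/6}\ell$. So we may assume that $|\tilde y|,|\mathsf Y_\ell|\leq\ell/10$. The graph of $\mathsf Y_\ell$ has curvature $\ell^{-2}\mathsf Y_\ell$, whence
\[
k=\ell^{-2}\mathsf Y_\ell+k_0+k_1,\qquad|k_1|\leq C_\mu\big(|\mathsf Y_\ell'|+|x\mathsf Y_\ell''|\big)\leq C_\mu E .
\]
By \eqref{h1}, the first term contributes at most $Cb^3/\ell^2\leq Cc^2b\leq b/8$ to \eqref{stable}.

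For the other two terms we use the polynomial $Q=\ell^2\tilde y-\tilde y^3/6-\tilde u$, which vanishes on the hook. Along $\eta$ we have
\[
Q=\ell^2(1-\sigma)\Delta y-\Delta u,\qquad|\sigma|\leq1/200 .
\]
The functions $Q$, $\ell^2\Delta y$, $\ell\Delta z$ and $\Delta u$ are $C\ell$-Lipschitz along $\eta$. The form $Q^2dx$ and Lemma \ref{peak} give $\|Q\|^2\leq C_\mu\e b^3$. Integrating by parts,
\[
\int(\ell^2\Delta y-\Delta u)^2dx=\int\big(\ell^4(\Delta y)^2+2\ell^2(\Delta z)^2+(\Delta u)^2\big)dx .
\]
The left side is at most $2\|Q\|^2+\ell^4\|\Delta y\|^2/100$. Applying Lemma \ref{peak} to each term on the right, we obtain
\[
\ell^2\|\Delta y\|+\|\Delta u\|\leq C_\mu\e^{1/2}b^{3/2}.
\]
Thus $|\int k_0\Delta y\,dx|=|\int k_0''\Delta u\,dx|\leq C_\mu b^{3/2}$. Using \eqref{h2} as well,
\[
\int E|\Delta y|\,dt\leq C_\mu\min\big\{\ell^{3/2}b^{1/2},\ \e^{1/2}\ell^{-3/2}b^{3/2}\big\}\leq C_\mu\e^{1/4}b .
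\]
For small $\e$ this proves \eqref{stable}.
\end{proof}

\subsection*{Switches}
The second family gives a convex graph an initial arc that is exactly a parabola.

\begin{lemma}\label{switch}
Let $\U_0$ be smooth near $0$, with $\U_0(0)=0$, $|\U_0'(0)|<1/10$ and $\U_0''(0)>0$. Suppose that a polynomial $P(x,z,u)$, of weighted degree at most $D/4-1$ and with $P_z(0)\neq0$, vanishes on the lifted graph. Then there are $\e>0$ and functions $\U_\rho\in C^\infty([-3\e,3\e])$, $0<\rho\leq\e$, such that:
\begin{itemize}
\item[(i)] $\U_\rho(x)=\U_0'(0)x+\frac14\U_0''(0)x^2$ for $x\leq0$;
\item[(ii)] $\U_\rho''\geq\frac13\U_0''(0)$, and $\U_\rho\to\U_0$ in $C^\infty_{\rm loc}((0,3\e])$ as $\rho\to0$;
\item[(iii)] the graph of $\U_\rho$, translated so that its point of abscissa $-\rho$ is the origin, is $\e$-stable.
\end{itemize}
\end{lemma}

\begin{proof}
Constants may depend on $\U_0$ and $P$, but not on $\rho$ or $\e$. We subtract from $y,z,u$ the polynomial in (i) and its first two primitives vanishing at $0$. On the given graph we then have $z=cx^3+O(x^4)$ with $c>0$, and $u=O(x^4)$. Normalize $P_z(0)=1$. Then $P(x,0,0)=-x^3A(x)$ for a polynomial $A$ with $A(0)=c$. The given graph satisfies $G=x^3$, where
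\[
G(x,z,u)=\frac{P(x,z,u)-P(x,0,0)}{A(x)} .
\]

Let $f_\rho(x)=x^3e^{-\rho/x}$ for $x>0$ and $f_\rho(x)=0$ for $x\leq0$. For $x>0$ and $\sigma=\rho/x$ we have
\[
x^2f_\rho'=(3x+\rho)f_\rho,\qquad f_\rho'''=(6+6\sigma+3\sigma^2+\sigma^3)e^{-\sigma}\in[0,6].
\]
We define the new graph by $y=u''$, where $u(x)$ solves $G(x,u',u)=f_\rho(x)$ with $u(0)=0$. By the implicit function theorem this equation reads $u'=\mathcal Z(x,u,f_\rho)$, where $\mathcal Z$ is smooth, $\mathcal Z(x,0,0)=0$ and $\partial_3\mathcal Z(0)=c$. So $u=0$ for $x\leq0$. Gronwall's lemma and differentiation give $u^{(j)}=O(x^{4-j})$ for $j\leq3$ and $u''''=cf_\rho'''+O(x)$, uniformly in $\rho$. This and continuous dependence prove (i) and (ii), and show that $|k|\leq C$.

To prove (iii) we translate test curves back to the present coordinates. This changes the lifts by a left translation close to the identity. The polynomial
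\[
Q=A^2\big(x^2G'-(3x+\rho)G\big)
\]
has bounded coefficients and vanishes on the new graph. Put $\phi=G-f_\rho(x)$. Then $Q=A^2(x^2\phi'-(3x+\rho)\phi)$. Along a test curve $\phi$ and $\phi'$ are $C$-Lipschitz and vanish at both ends. Hence $Q$ is $C\e$-Lipschitz, and Lemma \ref{peak} gives $\|Q\|^2\leq C\e b^3$. Integrating by parts,
\[
\int A^{-4}Q^2dx=\int(x^2\phi')^2dx+\int(18x^2+8\rho x+\rho^2)\,\phi^2dx .
\]
The quadratic form in $(x,\rho)$ is positive definite. So both integrands on the right are squares of $C\e$-Lipschitz functions, and Lemma \ref{peak} yields
\begin{equation}\label{s1}
\|x^2\phi'\|^2\leq C\e b^3 .
\end{equation}

Let $\mathcal I=\int|\Delta y|\,dt$. The function $\phi'$ vanishes on the lifted graph and is affine in $y$, with coefficient bounded away from $0$. Therefore
\[
|\Delta y|\leq C\big(|\phi'|+|\Delta z|+|\Delta u|\big)\leq C\big(|\phi'|+\mathcal I\big).
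\]
Define $\tau\geq b$ by $\tau^3=\e^{1/2}b$. By \eqref{time}, $\int_{|x|\geq\tau}x^{-4}dt\leq C\tau^{-3}$. So \eqref{s1} gives
\[
\int_{|x|\geq\tau}|\Delta y|\,dt\leq C\e^{1/4}b+C\e\,\mathcal I .
\]
On $\{|x|\leq2\tau\}$ the oscillation of $\Delta y$ is at most $C\sqrt{b\tau}$, by \eqref{time} and the first bound in \eqref{osc}. A test curve that meets $\{|x|\leq\tau\}$ either ends in $\{|x|\leq2\tau\}$, with $\Delta y=0$, or spends a time at least $\tau$ in $\{\tau\leq|x|\leq2\tau\}$. In both cases
\[
\int_{|x|\leq\tau}|\Delta y|\,dt\leq C\tau^{3/2}b^{1/2}+C\int_{|x|\geq\tau}|\Delta y|\,dt .
\]
Thus $\mathcal I\leq C\e^{1/4}b$ for small $\e$. As $|k|\leq C$, \eqref{stable} follows.
\end{proof}

\section{The barrier}\label{barrier}

An \emph{arc} is a plane curve $\kappa(t)=te^{i\varphi(t)}$, $0\leq t\leq2$, with $\varphi$ smooth and $|t\dot\varphi|<1/2$. Let $\nu$ be its lift. Fix a homogeneous norm $|\cdot|_N$ whose twelfth power is a polynomial, and let $\varrho=(x_1^2+x_2^2)^{1/2}$. For a nonnegative $\psi\in C_c^\infty((0,2))$, the \emph{barrier} is the smooth horizontal form
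\[
\alpha=\psi(\varrho)^{12}\,\big|\nu(\varrho)^{-1}n\big|_N^{12}\,d\varrho .
\]
On $M=N\times\R^m\times\R^2\ni(n,\zeta,v,\xi)$ we consider the distribution of rank $3$ whose horizontal curves have $n$ horizontal and
\begin{equation}\label{M}
d\zeta=\omega,\qquad d\xi=\alpha+v^{26}dx_1 .
\end{equation}
The metric is $dx_1^2+dx_2^2+dv^2$. Let $X_1,X_2,X_3=\partial_v$ be the frame dual to $dx_1,dx_2,dv$.

For any smooth horizontal form $\alpha$, the brackets of length at least $4$ are combinations of $\partial_\zeta$ and $\partial_\xi$ with coefficients independent of $(\zeta,\xi)$, so they commute. They span all these directions at each point, by the choice of $\omega$ and because $(\mathrm{ad}\,X_3)^{26}X_1=26!\,\partial_\xi$. Thus the distribution is bracket generating and satisfies $(C_4)$.

The lift of $(\kappa,0)$ to $M$ has $\xi=0$. A \emph{competitor} is a curve $(\eta,v)$ in $\R^3$, starting at $0$, whose lift has the same end-point as that of $(\kappa|_{[0,1]},0)$. We call the pair $(\kappa,\psi)$ \emph{minimal} if every competitor that is not longer than $\kappa|_{[0,1]}$ is a reparametrization of it.

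\begin{proposition}\label{persist}
Let $(\kappa,\psi)$ be minimal, with $\psi>0$ on $[R/2,3/2]$ and $0<R<1/4$. Let $\kappa_j\to\kappa$ in $C^\infty_{\rm loc}((0,2])$ be arcs, and let $0\leq\psi_j\to\psi$ in $C_c^\infty((0,2))$. Suppose that, in fixed coordinates $(x,y)$, each $\kappa_j|_{[0,3R]}$ is an initial part of a $4R$-stable graph. Then $(\kappa_j,\psi_j)$ is minimal for all large $j$.
\end{proposition}

\begin{proof}
Define a Lipschitz $1$-form $\beta_j$ on the disc $\varrho\leq2$ as follows. For $\varrho\leq2R$ it is the form $\beta$ of the stable graph. For $\varrho\geq5R/2$ it is the scalar product with the unit tangent of $\kappa_j$ at $\kappa_j(\varrho)$. In between we take a convex combination, with a fixed cutoff function. Then $|\beta_j|\leq1$, and $\beta_j$ is the unit tangent along $\kappa_j$. The forms $\beta_j$ converge smoothly near compact subsets of $\kappa((0,2))$.

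Suppose that, for infinitely many $j$, there is a unit speed competitor $(\eta_j,v_j)$ for $(\kappa_j,\psi_j)$ that is different from $\kappa_j|_{[0,1]}$ and not longer. A subsequence converges uniformly to a competitor for $(\kappa,\psi)$, which by minimality is $\kappa|_{[0,1]}$. The lengths converge, so the velocities converge in $L^2$. Hence
\[
b_j=\int\big(1-\beta_j(\dot\eta_j)\big)\,dt\longrightarrow0 .
\]
We take $j$ large and drop the index; the constants below do not depend on it. We have $\int(|\dot\eta-\beta|^2+\dot v^2)\,dt\leq2b$. If $b=0$, then $v=0$ and $\eta$ is the integral curve of $\beta$ from the origin, which is $\kappa$. So $b>0$.

Let $n(t)$ be the lift of $\eta$, let $\varrho=|\eta(t)|$, and put $f=\psi(\varrho)|\nu(\varrho)^{-1}n|_N$. The function $f$ is $C$-Lipschitz, because the derivatives of the norm along left- and right-invariant fields of the first layer are bounded. Where $\psi(\varrho)\neq0$, the radial component of $\beta(\eta)$ is at least $4/5$. There, $\dot\varrho\geq1/2$ outside a set of times of measure $Cb$. Also $|v|\leq C\sqrt b$, so \eqref{M} gives
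\[
\int f^{12}\dot\varrho\,dt=-\int v^{26}dx_1\leq Cb^{13}.
\]
By Lemma \ref{peak}, $\int f^{12}dt\leq Ch^{12}$, where $h=b^{13/12}$.

After first reaching $R$, the radius $\varrho$ stays in $[R/2,3/2]$. On this time interval the distance $\delta=d(\nu(\varrho),n)$ therefore satisfies $\int\delta^{12}dt\leq Ch^{12}$. Choose a time $t_0$ in it, before $\varrho$ first reaches $2R$, with $\delta(t_0)\leq Ch$. Let $\eta'$ be $\eta|_{[0,t_0]}$ followed by the projection of a shortest curve from $n(t_0)$ to $\nu(\varrho(t_0))$. Let $\Gamma=\kappa|_{[0,\varrho(t_0)]}$.

We apply Lemma \ref{ladder} to $\nu(\varrho(t))$ and $n(t)$ for $t\geq t_0$. The exponent is $4$ for $\omega$, by Lemma \ref{loop}, and $2$ for $\beta$, by Stokes' theorem. Since $\omega$ has the same integral over $\eta$ and $\kappa|_{[0,1]}$, we get
\begin{gather*}
\Big|\int_{\eta'}\omega-\int_\Gamma\omega\Big|\leq Ch^3=Cb^{13/4},\\
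L(\kappa|_{[0,1]})-\int_\eta\beta\leq\int_\Gamma\beta-\int_{\eta'}\beta+Ch .
\end{gather*}
In the integral over $\eta'$ we may use the form of the graph, at the cost of $O(h)$. For large $j$, the curve $\eta'$ parametrized by arc length is thus a test curve with parameter $2b$. By \eqref{stable},
\[
L(\eta,v)=b+\int_\eta\beta\geq L(\kappa|_{[0,1]})+\frac b2-Cb^{13/12}>L(\kappa|_{[0,1]}),
\]
a contradiction.
\end{proof}

\section{A length-minimizing spiral}\label{spiral}

We call a minimal pair $(\kappa,\psi)$ \emph{$R$-admissible} if $\psi>0$ on $[R/2,3/2]$ and $\kappa|_{[0,3R]}$ is an initial part of a $4R$-stable graph. The segment $\kappa(t)=t$, with a suitable $\psi$, is $R$-admissible for $R=1/8$.

An $R$-admissible pair can be modified in the following way. Suppose that we have a sequence of $\e$-stable graphs, smooth for $x\geq0$, that converge to an initial part of $\kappa$ smoothly away from the origin. Fix a small $R'\leq\min\{R,\e\}/8$.

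First we add to $\psi$ a small multiple of a nonnegative function in $C_c^\infty((0,2))$ that is positive on $[R'/2,3/2]$. The pair remains minimal, by Proposition \ref{persist} with radius $R$. Then we replace $\kappa$ on $[0,3R']$ by one of the graphs, and interpolate the two phases on $[3R',4R']$ with a fixed cutoff function. By Proposition \ref{persist} with radius $R'$, the new pair is $R'$-admissible if the graph is far enough along the sequence. Both operations change $\alpha$ as little as we wish in $C^\infty_{\rm loc}(N)$.

\begin{proof}[Proof of Theorem \ref{B}]
We start from the segment and proceed in rounds. At the beginning of round $n$, an initial part of $\kappa$ is a parabola $y=\mu x^2$, $\mu\geq0$, in suitable coordinates. We make three modifications.

(1) We insert a hook, using Lemma \ref{hook}. We take $\ell$ so small that the curvature at the origin is at least $64n$. The initial phase $\varphi(0)$ decreases by the fixed angle $\theta_0=\arctan|\mathsf Y'(0)|$.

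(2) We insert a switch, using Lemma \ref{switch} with $P=P_0(\tilde z/\ell^2,\tilde u/\ell^3)$. Now $\kappa$ starts with an arc of a parabola whose axis is not normal to the initial tangent.

(3) We rotate the coordinates so that the $x$-axis is the initial tangent. The parabola becomes $(s+a_1s^2,\,a_2s^2)$, with $a_1\neq0$ and $a_2>0$. On its lift $z=Z(s)$, where $Z(s)=a_2(s^3/3+a_1s^4/2)$. Let $s_1,s_2$ be the roots of $s+a_1s^2=x$. By symmetry in the roots,
\[
P=(z-Z(s_1))(z-Z(s_2))
\]
is a polynomial in $(x,z)$. It vanishes on the lift, and
\[
P_z(0)=-Z(-1/a_1)=-\frac{a_2}{6a_1^3}\neq0 .
\]
We insert the corresponding switch. By Lemma \ref{switch}(i), the arc then starts with the parabola $y=\mu'x^2$, $\mu'>0$, from its point of abscissa $-\rho$.

At this point the tangent has slope $-2\mu'\rho$. So after the translation, the initial arc is $y=\mu'x^2+\lambda x$, with $\lambda=-2\mu'\rho$ as small as we wish. To remove this slope we use the following variant of Lemma \ref{switch} in step (3). For each small $\rho$, choose the coordinates $(x,y)$ so that the given parabola satisfies
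\[
\U_0'(0)=\tfrac12\rho\,\U_0''(0).
\]
By the implicit function theorem this is a further rotation by an angle $O(\rho)$. The polynomial in (i) then has its vertex exactly at $x=-\rho$. The polynomial $P$, defined by the same elimination of $s$, depends continuously on the angle. Hence all constants in the proof of Lemma \ref{switch} are uniform, and the graphs obtained are $\e$-stable for a fixed $\e$. Proposition \ref{persist} and its proof hold unchanged for such a convergent sequence of coordinate systems. With this choice the arc starts with $y=\mu'x^2$, $\mu'>0$, and the next round can begin.

In steps (2) and (3) we take $\rho$ so small that $\varphi(0)$ changes by at most $\theta_0/4$. Each round then decreases $\varphi(0)$ by at least $\theta_0/2$.

In every modification after the first, we may also arrange that the new curvature on $[0,4R']$ is at least one quarter of the old curvature at the origin. On $[0,3R']$ this follows from $\mathsf Y''>0$ or from Lemma \ref{switch}(ii). On $[3R',4R']$ it follows from smooth convergence, once $R'$ is small. Therefore every modification made after step (1) of round $n$ has curvature at least $n$ on the interval where it acts. Finally, we make the successive changes of $\alpha$ so small that the barriers $\alpha_n$, taken at the end of round $n$, converge in $C^\infty_{\rm loc}(N)$ to a smooth horizontal form $\alpha$.

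The corresponding arcs $\kappa_n$ are eventually constant on compact subsets of $(0,2]$. They converge to a Lipschitz curve $\kappa(t)=te^{i\varphi(t)}$, smooth for $t>0$, whose curvature $k(t)$ tends to $+\infty$ as $t\to0^+$. Let $s$ denote arc length. The function $t^2\,d\varphi/ds=\det(\kappa,d\kappa/ds)$ tends to $0$ at the center, and its derivative with respect to $t$ is $t\,k(t)$. Hence, for small $t$,
\[
\dot\varphi(t)\geq\frac{d\varphi}{ds}\geq\frac12\inf_{(0,t]}k\longrightarrow\infty\qquad\text{as }t\to0^+ .
\]
At the radius $4R'$ of each modification, $\varphi$ is within $1/5$ of the initial phase before that modification, because the arc was a graph of slope at most $1/10$ up to that radius. As $\varphi$ is monotone near $0$, we get $\varphi(t)\to-\infty$.

Let $M$ carry the structure \eqref{M} with the limit form $\alpha$. The commutators of the frame have no component along $x_1,x_2,v$, so these are the horizontal exponential coordinates. Thus the lift $\gamma$ of $(\kappa|_{[0,1]},0)$ is a spiral, and $\xi=0$ along it.

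Suppose that a horizontal curve with the same ends is shorter than $\gamma$. Lift its projection to $\R^3$ using $\alpha_n$ in place of $\alpha$. The end-point differs from that of the lift of $(\kappa_n|_{[0,1]},0)$ by $o(1)$ as $n\to\infty$. By Chow's theorem, appending a plane curve of length $o(1)$ corrects the coordinates in $N\times\R^m$. A square of side $d$ in the $(x_1,v)$-plane changes only $\xi$, by $\pm d^{27}$, so it corrects $\xi$ at cost $o(1)$. Since $L(\kappa_n|_{[0,1]})\to L(\gamma)$, for large $n$ we obtain a competitor shorter than $\kappa_n|_{[0,1]}$. This contradicts the minimality of the $n$-th pair.

So $\gamma$ is length-minimizing, and the theorem is proved for $r=3$. For $r>3$ we take the product of $M$ with the Euclidean space $\R^{r-3}$.
\end{proof}

\end{document}
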